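\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\R}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\GG}{\mathbb G}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\eps}{\epsilon}
\numberwithin{equation}{section}

\title{Convergence of the Cheeger constant and the local-global limit of random hyperbolic surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
This paper concerns optimization problems on a typical hyperbolic surface of large genus. The model example is the Cheeger constant
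$$h(X)=\inf\Big\{\frac{\ell(\partial A)}{\Area(A)}\;\Big|\; A\subset X \mbox{ a smooth domain},\ 0<\Area(A)\le \tfrac12\Area(X)\Big\}.$$
Mirzakhani \cite{M2} discovered that $h(X)$ stays bounded away from zero, with probability tending to one, when $X$ is drawn from the moduli space $\M_g$ with the Weil-Petersson measure. We show that $h(X)$ converges to a deterministic constant. So does the optimum of every variational problem given by a continuous local functional.

\medskip\noindent
{\bf Notation.} A {\em random surface} in a moduli space has the normalized Weil-Petersson law. We write $V_{g,s}(L)$ for the volume of the moduli space with $s$ boundary geodesics of lengths $L=(L_1,\dots,L_s)$, and $V_{g,s}=V_{g,s}(0)$. Compact sets are compared in the Hausdorff distance, and $[n]=\{1,\dots,n\}$.

\subsection{}
{\bf Statistics of functions on a surface.}
Let $\mathcal B_q=L^\infty(\HH,[0,1]^q)$ with the weak-$*$ topology. This is a compact metrizable space. Let $X$ be an oriented hyperbolic surface of finite area and let $f:X\to[0,1]^q$ be measurable. A unit tangent vector $v$ of $X$ determines a covering $\HH\to X$ which sends a fixed base vector to $v$. Pulling $f$ back gives $f_v\in\mathcal B_q$. The {\em statistic} of $f$ is the law of $f_v$ when $v$ is uniform. Define
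$$\Q_q(X)=\mbox{the closure of the set of statistics of all } f:X\to[0,1]^q .$$
This is a compact set of probability measures on $\mathcal B_q$. It records which local patterns can be realized, and in which proportions, by a function on the whole of $X$. It is the analogue for surfaces of the {\em local-global} invariants of graphs \cite{BR}, \cite{HLS}.

\subsection{}
{\bf New results.}

\medskip\noindent
{\bf I) The local-global limit.}
\begin{theo}\label{main}
For every $q\geq 1$ there is a deterministic compact set $\Q_q$ such that, for a random $X\in\M_g$,
$$\Q_q(X)\longrightarrow \Q_q\quad\mbox{in probability as } g\to\infty .$$
\end{theo}
In particular, for any continuous function $\Phi$ of the statistic, $\sup_f\Phi$ converges in probability to a constant.

\medskip\noindent
{\bf II) Isoperimetry.} For $0<t<1$, let $I_X(t)$ be the infimum of $\ell(\partial A)/\Area(X)$ over smooth domains of area $t\Area(X)$.
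\begin{theo}\label{cheeger}
There is a continuous function $I:(0,1)\to(0,\infty)$ such that, for a random $X\in\M_g$, the profile $I_X$ converges to $I$ in probability, uniformly on compact sets. Moreover,
$$h(X)\longrightarrow h_*=\min_{0<t\le 1/2}\frac{I(t)}{t}\quad\mbox{in probability as } g\to\infty .$$
\end{theo}
By \cite{M2} and \cite{BCP} we have $0<h_*\le 2/\pi$. Our proof gives neither the value of $h_*$ nor a rate of convergence.

\subsection{}
Integration over moduli space counts the candidates for an optimum, but it does not show that any exist. We therefore compare surfaces of different genera directly, by presenting them as random gluings of ideal triangles.

We add one cusp and take the Delaunay triangulation. Its local limit is a Poisson-Delaunay tessellation of $\HH$ (Theorem \ref{local}). Once the triangles are sorted into finitely many types, most edges can be reglued at random without changing the Weil-Petersson density. Regluing usually creates more cusps, but volume estimates show that this enlarges the total mass only by a polynomial factor (\S\ref{reglue}). The problem is thus reduced to one about uniform gluings, which is treated in \S\ref{Gl}. In \S\ref{Rs} we fill in the cusp and prove the two theorems.

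\subsection{}
{\bf Notes and remarks.}
\begin{itemize}
\item The large genus behavior of several other invariants considered in \cite{M2} is known. See \cite{MP} for the systole and \cite{NWX} for the separating systole. The first eigenvalue tends to $1/4$ \cite{AM}, \cite{HMT}. The survey \cite{Pe} describes these developments.
\item Random surfaces converge to $\HH$ in the sense of Benjamini and Schramm \cite{M2}, \cite{Mo}. This does not control $h(X)$, and the inequalities of Cheeger and Buser only confine $h(X)$ to an interval. Budzinski, Curien and Petri \cite{BCP} proved that $\limsup_g\sup_{\M_g}h\le2/\pi$.
\item The tessellation in Theorem \ref{local} was constructed in \cite{DCELU}, following \cite{BCP}. Budd and Curien \cite{BC} study Delaunay triangulations of random surfaces of genus zero. To our recollection, they have also anticipated a local limit of this kind in high genus.
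\item The combinatorial statement of \S\ref{Gl} is of the kind conjectured in \cite{BR} and \cite{HLS}. Here it serves as a tool, and we prove it in full for lack of a published reference. Exchanging edges one at a time comes from the interpolation method \cite{GT}, \cite{BGT}, whose convexity hypothesis is not available to us. We also borrow pinning \cite{CKPZ}, the energy increment argument \cite{FK}, and Marton's coupling \cite{Ma}.
\end{itemize}

\noindent
{\bf Questions.}
\begin{itemize}
\item What is $h_*$? Is the minimum in Theorem \ref{cheeger} attained at $t=1/2$?
\item Does $\sup_{\M_g}h$ also tend to $h_*$?
\end{itemize}

\section{Background and notation}\label{BN}

\subsection{}
{\bf Integration and volumes.}
We use Mirzakhani's integration formula \cite{M1} in the following form. A surface with a distinguished multicurve of given type is described by the lengths of the curves, a twist in $\mathbb R/\ell\mathbb Z$ for each curve of length $\ell$, and the moduli of the pieces. The Weil-Petersson measure is the product measure in these parameters. Symmetry factors for one-holed tori occur only in upper bounds, where they do no harm.

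Put $m=2g-2+s$. By \cite{MZ} there is $C_0>0$ such that, for fixed $s$,
\begin{equation}\label{V1}
V_{g,s}\sim C_0\,(4\pi^2)^m\,m!\,m^{-3/2}\qquad(g\to\infty).
\end{equation}
The inequality $V_{g-1,s+4}\le V_{g,s+2}$ of \cite{M2} then gives
\begin{equation}\label{V2}
V_{g,s}\le C\,(4\pi^2)^m\,m!\,m^{-3/2}\qquad\mbox{for all } g,s .
\end{equation}
By \cite{MP} and \cite{NWX},
\begin{equation}\label{V3}
1-C_s\frac{\sum L_i^2}{g}\ \le\ \frac{V_{g,s}(L)}{V_{g,s}}\prod_i\frac{L_i}{2\sinh(L_i/2)}\ \le\ 1 .
\end{equation}

\subsection{}\label{Del}
{\bf Horocycles and Delaunay triangulations.}
See \cite{P1} for the material in this subsection. We identify the space of horocycles equivariantly with $\mathcal H=(\mathbb R^2-0)/\pm1$, so that $(1,0)$ is the line $\operatorname{Im}z=1$. Let $du$ be Lebesgue measure on $\mathcal H$, and let $|R|$ denote the measure of $R\subset\mathcal H$. The horoballs containing a given point form a set of measure $\pi/2$, and a strip of width one in a horoball has area one. Hence the Liouville measure on $T^1\HH$, with total angle $2\pi$, equals
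\begin{equation}\label{liou}
4\,du\,dx,
\end{equation}
where $x$ is arc length along the horocycle $u$.

The {\em $\lambda$-length} of a pair $u,v\in\mathcal H$ is $|\det(u,v)|$. In an ideal triangle with $\lambda$-lengths $a,b,\lambda$, the horocyclic arc opposite the side $\lambda$ has length $\lambda/ab$. If this side is $e$ and the opposite vertex, or {\em apex}, is $u$, we put
$$\kappa_e(u)=\frac{a^2+b^2-\lambda^2}{2ab}.$$
An edge $e$ of an ideal triangulation, with apexes $u$ and $u'$, is {\em Delaunay} if $\kappa_e(u)+\kappa_e(u')>0$. Equivalently $Q(u')>1$, where $Q$ is the quadratic form on $\mathbb R^2$ equal to $1$ at $u$ and at both ends of $e$.

On almost every cusped surface with horocycles, every system of disjoint simple arcs extends to a unique ideal triangulation whose other edges are all Delaunay. Existence follows by flipping bad edges, a process which terminates \cite{TW}. For uniqueness, embed $\mathcal H$ as the light cone by $u\mapsto u\otimes u$. The forms $Q$ of the triangles fit together to a piecewise linear function which is strictly concave across Delaunay edges. On each component of the complement of the lifted arcs, it is therefore the least concave homogeneous function equal to $1$ at the vertices. The empty system gives {\em the} Delaunay triangulation.

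For a triangulated surface of genus $g$ with $s$ horocycles of lengths $\rho_i$,
\begin{equation}\label{penner}
\prod_e d\log\lambda_e=4^{-(2g-2+s)}\;d\mathrm{Vol}_{wp}\prod_i d\log\rho_i .
\end{equation}
Indeed, up to sign the Weil-Petersson form is twice the integral skew form of the triangulation in the variables $\log\lambda_e$ \cite{P2}. By \cite[\S2]{BL}, that skew form has Pfaffian $2^g$ modulo its kernel. Also, the vectors $k_i$ which count ends of edges at the $i$-th cusp span a sublattice of index $2$ in the kernel. The form therefore contributes $2^{-(3g-3+s)-g}$ to (\ref{penner}), and the scaling directions $k_i/2$ contribute $2^{1-s}$.

\subsection{}
{\bf Entropy.}
In \S\ref{Gl}, the symbols $H$, $I$ and $\KL$ denote entropy, mutual information and relative entropy. If $E$ takes values in a specified finite set $\mathcal E$, its {\em deficiency} given $O$ is
$$D(E\mid O)=\log|\mathcal E|-H(E\mid O).$$
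It is nonnegative and obeys the chain rule, and
$$D(E\mid O)\le D(E\mid O,Z)\le D(E\mid O)+H(Z).$$
Marton's inequality \cite{Ma} states that if $P$ is a product measure with $N$ factors, then any law $P'$ can be coupled with $P$ so that on average at most $\sqrt{N\KL(P'\|P)/2}$ coordinates differ.

\section{Random gluings of triangles}\label{Gl}

Take $n$ triangles, each with sides numbered $1,2,3$ and with a {\em type} from a fixed finite set. The {\em class} of a side consists of its number and the type of its triangle. A {\em gluing} $M$ is a perfect matching of the $3n$ sides, and its pairs are called edges. The {\em frequencies} of $M$ are the numbers of edges joining each pair of classes, divided by $n$.

Color the triangles with $q$ colors. Starting from a triangle, leave in turn through the sides named by a word of length at most $r$ in $\{1,2,3\}$. The {\em $r$-view} from the triangle records, for each such word, the type and color of the triangle reached and the side of arrival. Let $\R_{q,r}(M)$ be the set of laws of the $r$-view from a uniform triangle, over all colorings. Changing $j$ edges moves this set by $O_r(j/n)$ in total variation, whatever the number of types.

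\begin{prop}\label{gluing}
Let $M_n$ be gluings whose frequencies converge as $n\to\infty$, and let $\gamma$ be a uniform class-preserving permutation of the sides. Then $\R_{q,r}(\gamma M_n)$ converges in probability to a compact set which depends only on the limiting frequencies. The probability that the distance to this set exceeds a fixed $\delta>0$ is exponentially small in $n$.
\end{prop}

We first treat independent edges. Fix $\alpha_1,\dots,\alpha_p>0$. Let $\GG_n$ be the graph on $[n]$ with $\lfloor\alpha_in\rfloor$ edges of {\em sort} $i$, each an independent uniform ordered pair. Fix a finite set $A$. The {\em statistic} $\nu=(\nu_0,\dots,\nu_p)$ of a coloring $\sigma\in A^n$ consists of the empirical law of $\sigma_x$ over the vertices and, for each sort, that of $(\sigma_x,\sigma_y)$ over the edges. Let $\mathcal S(\GG_n)$ be the set of all statistics, and let
$$\phi_n(\nu)=\EE\operatorname{dist}(\nu,\mathcal S(\GG_n)).$$

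\begin{prop}\label{iid}
If $\liminf\phi_n(\nu)=0$, then $\lim\phi_n(\nu)=0$. Consequently $\mathcal S(\GG_n)$ converges in probability to $\{\nu\mid\lim\phi_n(\nu)=0\}$.
\end{prop}
The second assertion follows from the first by compactness, because the distance is concentrated around its mean by bounded differences.

Assume that $\liminf\phi_n(\nu)=0$. We have $\phi_N(\nu)-\phi_{N'}(\nu)\to0$ when $N/N'\to1$. So we can choose an even $k=k(n)$ such that $N=kn$ satisfies $\phi_N(\nu)\to0$. Let $G=\GG_N$, and let $\sigma$ be a coloring of $G$ whose statistic tends to $\nu$ in probability. We call the edges of $G$ {\em old}. Keeping $\sigma$, we will turn $G$ into nearly $k$ disjoint copies of $\GG_n$.

Until the end of \S\ref{iter}, all limits are taken along an arbitrary nonprincipal ultrafilter on the integers $n$.

\subsection{}
{\bf Stable fields.}
The {\em rows} of $[k]\times[n]$ are the sets $\{i\}\times[n]$. A {\em short pair} is an ordered pair of elements of one row. The {\em input} consists of the following independent data:
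\begin{itemize}
\item a variable $\omega$, made up of $(G,\sigma)$ and independent auxiliary variables;
\item a uniform bijection $\beta:[k]\times[n]\to[N]$;
\item $O(N)$ {\em tickets} $(z,\xi)$, where $z=(z^1,\dots,z^K)$ is a list of boundedly many independent uniform short pairs, and $\xi$ is uniform on $[0,1]$.
\end{itemize}
We may enlarge the input at any time by further auxiliary variables and tickets. A permutation of $[k]$ acts on $\beta$ and on the lists by {\em renaming the rows}.

Let $\iota$ be an involution of $[k]$ without fixed points. An {\em $\iota$-flip} either exchanges $\beta(i,x)$ with $\beta(\iota i,x)$ for one $(i,x)$, or applies $\iota$ to the list of one ticket. The flips commute and preserve the law of the input. The product of all of them renames the rows by $\iota$.

A {\em perturbation} is a sequence of couplings of two copies of the input with the following properties. The variable $\omega$ is the same in both. The bijection and lists of the second copy come from those of the first by a random set of $\iota$-flips, for some deterministic $\iota=\iota(n)$. The expected number of flips and of changed variables $\xi$ is $o(N)$.

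Let $Y$ be a function of the input with $O(N)$ coordinates, each in a fixed compact subset of a Euclidean space. We call $Y$ {\em stable} if it is unchanged by renaming the rows, and if
$$\EE\sum_x|Y_x-Y'_x|=o(N)$$
for every perturbation, where $Y'$ is computed from the second copy. A {\em field} is such a vector indexed by $[N]$. For $e=(x,y)$ we write $Y_e=(Y_x,Y_y)$. A vector is {\em finite} if its coordinates lie in a fixed finite set.

The field $\sigma$ is stable. Coordinatewise continuous functions of stable fields are stable, and so are their averages, viewed as constant fields. A stable field has arbitrarily fine finite stable roundings: use cells whose boundaries are null for the limiting law of $Y_x$ with $x$ uniform.

Let $u$ be a uniform element of $[N]^2$, and let $u'$ be the image under $\beta$ of a uniform short pair.

\begin{lemm}\label{rows}
Let $Y$ be a real stable field, let $T_i$ be the average of $Y\circ\beta$ on row $i$, and let $\bar T$ be the average of $Y$. Then $\frac1k\sum_i\EE|T_i-\bar T|\to0$.
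\end{lemm}
\noindent{\bf Proof.}
By averaging over involutions, it suffices to show that $\frac1k\sum_i\EE|T_i-T_{\iota i}|\to0$ for every sequence $\iota$. Generate the bijection and the lists by applying a uniform set $s$ of $\iota$-flips to an independent sample of them. Let $W$ consist of this sample and $\omega$. Given $W$, the pair $(s,\xi)$ has a product law with $O(N)$ factors.

Let $Z$ be the vector $T$ rounded to multiples of $1/n$. Then $H(Z)=O(k\log n)=o(N)$. Apply Marton's inequality conditionally on $(W,Z)$. It gives $(s',\xi')$ with the product law, independent of $(W,Z)$, at expected Hamming distance $o(N)$ from $(s,\xi)$. This defines a perturbation, so
$$\frac1k\sum_i\EE|Z_i-T'_i|\to0 .$$
Replacing $s'$ by its complement preserves its law given $(W,Z)$ and turns $T'_i$ into $T'_{\iota i}$. Hence also $\frac1k\sum_i\EE|Z_i-T'_{\iota i}|\to0$. The triangle inequality completes the proof. \hfill$\Box$

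\medskip
Thus any stable field has asymptotically the same empirical law on a typical row as on $[N]$. In particular $Y_u$ and $Y_{u'}$ have the same limiting law.

An {\em observation} is a tuple consisting of a discrete function of $\omega$, the bijection $\beta$, the lists of a set of tickets determined by that function, and a finite stable vector.

\begin{lemm}\label{pin}
Let $Y$ be a finite stable field and $O$ an observation. There are deterministic sets $S\subset[N]$ with $|S|=o(N)$ such that the conditional laws $\pi_x$ of $Y_x$ given $(O,Y_S)$ have the following properties.
\begin{enumerate}
\item If $H(Z)=o(N)$, where $Z$ is defined on any extension of the probability space, then $\sum_xI(Y_x;Z\mid O,Y_S)=o(N)$.
\item For $(x,y)=u$ or $u'$, the conditional law of $(Y_x,Y_y)$ given $(O,Y_S)$ is $\pi_x\otimes\pi_y+o(1)$ in probability.
\item The field $\pi$ is stable.
\end{enumerate}
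\end{lemm}
\noindent{\bf Proof.}
Put $\bar H(S)=\frac1N\sum_xH(Y_x\mid O,Y_S)$ and
$$H_*=\lim_{\eta\downarrow0}\,\lim_n\,\min_{|S|\le\eta N}\bar H(S).$$
By a diagonal choice, take $|S|=o(N)$ with $\bar H(S)\to H_*$.

Fix $\eta>0$ and enlarge $S$ by $\lfloor\eta N\rfloor$ independent uniform vertices, one at a time. By the chain rule, the amounts of information which their values successively give about $Z$ add up to at most $H(Z)$. So there is $S'\supset S$ with $|S'|\le2\eta N$ and $\sum_xI(Y_x;Z\mid O,Y_{S'})=o(N)$. Therefore
$$\frac1N\sum_xH(Y_x\mid O,Y_S,Z)\ge\bar H(S')-o(1).$$
Letting $\eta\to0$ proves (1).

For (2), take for $Z$ the position and value of one uniform vertex, or of one uniform vertex in each row, and use Pinsker's inequality.

For (3), note first that renaming the rows preserves $Y$ and the $\sigma$-algebra of $(O,Y_S)$, so it preserves $\pi$. Given a perturbation, let $Z$ record the flips, the discrepancies between the finite vectors in $O$ and $O'$, and the values $Y_S,Y'_S$. Then $H(Z)=o(N)$, and $(O,Z)$ and $(O',Z)$ generate the same $\sigma$-algebra $\mathcal F$. By (1), on average over $x$, the laws $\pi_x$ and $\pi'_x$ are within $o(1)$ of the laws of $Y_x$ and $Y'_x$ given $\mathcal F$. These two are close because $Y$ is stable. \hfill$\Box$

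\subsection{}
{\bf Replacing a batch of edges.}
A {\em new edge} is a pair $f=(z,l)$, where $z$ is the list of a ticket and $l\in[K]$. It {\em selects} the short pair $z^l$.

\begin{lemm}\label{batch}
For all $\eps,L>0$ there is $\eta>0$ with the following property. Let $O$ be an observation and $O_1=(\sigma,O)$. Let $e=(e_1,\dots,e_b)$, with $b/N$ bounded below, be a list of old edges which is a function of $\omega$ and is exchangeable given $O_1$. Suppose that the empirical law of the $\sigma_{e_j}$ tends to $\nu_i$ in probability, and that
$$D(e_1\mid O_1)\le L,\qquad D(e_b\mid O_1,e_{<b})\le D(e_1\mid O_1)+\eta .$$
Then there are new edges $f_j=(z_j,l_j)$, $j\le b$, on fresh tickets, such that the vector $(l_j)$ is stable and:
\begin{itemize}
\item[(a)] $D(f\mid O_*)\le D(e\mid O_*)+\eps b+o(N)$, both for $O_*=O$ and for $O_*=O_1$;
\item[(b)] if $N_t(a,a')$ counts the selected pairs in row $t$ with colors $(a,a')$, then
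$$\sum_{t,a,a'}\EE\big|N_t(a,a')-\tfrac bk\nu_i(a,a')\big|\le\eps b+o(N).$$
\end{itemize}
\end{lemm}
\noindent{\bf Proof.}
Fix $\theta>0$, small in terms of $\eps$. The sign $\approx$ will denote an error whose limit can be made arbitrarily small by taking $\eta$ small and $K$ large in terms of $\theta$, $L$ and $|A|$ only.

Let $e^*$ have the law of $e_1$ given $O_1$, and be conditionally independent of the input. The law of the pair (input, $e^*$) has relative entropy at most $L$ with respect to that of (input, $u$). In particular, an event of probability $o(1)$ for $u$ has probability $o(1)$ for $e^*$.

\smallskip\noindent{\em Step 1: labels.}
Call a finite stable field $\tau$, on any enlargement of the input, {\em admissible} if $H(\tau\mid O_1)=o(N)$. Its {\em energy} is the relative entropy of the limiting law of $\tau_{e^*}$ with respect to that of $\tau_u$. This is at most $L$. Choose an admissible $\tau$ whose energy is within $\eta$ of the supremum. Let $w_0$ be the density of the first limiting law with respect to the second.

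We claim that for every stable field $Y$ and every continuous function $\psi$,
\begin{equation}\label{test}
\big|\EE\psi(Y_{e^*})-\EE\, w_0(\tau_u)\psi(Y_u)\big|\le\sqrt{2\eta}\,\|\psi\|_\infty+o(1).
\end{equation}
If $Y$ is admissible, the energy of $(\tau,Y)$ exceeds that of $\tau$ by at most $\eta$. Then (\ref{test}) follows from the chain rule and Pinsker's inequality. In general we may assume by rounding that $Y$ is finite. Apply Lemma \ref{pin} to $Y$ and $(O_1,\tau)$, obtaining a field $\pi$. By part (2), both terms of (\ref{test}) change by $o(1)$ when $Y$ is replaced by $\pi$ and $\psi$ by its bilinear extension. The stable roundings of $\pi$ are functions of $(O_1,\tau,Y_S)$, so they are admissible. This proves the claim.

Consider the constant stable field
$$\mathsf m(a,a')=N^{-2}\sum_{x,y}w_0(\tau_x,\tau_y)\,1\{\sigma_x=a,\ \sigma_y=a'\}.$$
By exchangeability, the law of $\sigma_{e^*}$ given the input tends to $\nu_i$. Apply (\ref{test}) to the function $(\mathsf m-\nu_i)(\sigma_x,\sigma_y)$, truncated to $[-1,1]$. This bounds $\EE\sum_{a,a'}\min(|\mathsf m-\nu_i|,|\mathsf m-\nu_i|^2)$ by $\sqrt{2\eta}+o(1)$. Hence
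\begin{equation}\label{marg}
\EE\|\mathsf m-\nu_i\|_1\approx0,\qquad\EE|\bar w_0-1|\approx0,
\end{equation}
where a bar denotes the average over $[N]^2$.

\smallskip\noindent{\em Step 2: the new edges.}
Put $B=\exp((L+1)/\theta)$ and $w_1=(1-\theta)\min(w_0,B)$. The bound on the energy gives $\lim\EE(w_0-w_1)(\tau_u)\le2\theta$. Let $c\in[\theta,1]$ be a stable rounding, to within $\eta$, of the constant field $\max(\theta,1-\bar w_1)$. Adjoin $c$ to $\tau$ and set $w=w_1+c$. By (\ref{marg}),
\begin{equation}\label{w}
\theta\le w\le B+1,\qquad\EE|\bar w-1|\approx0,\qquad\lim\EE c\le4\theta .
\end{equation}

On each fresh ticket, use $\xi_j$ to choose $l_j=l$ with probability proportional to $w(\tau_{\beta z_j^l})$. Under a perturbation, $l_j$ can change only if the ticket changes or its list meets a position where $\tau\circ\beta$ changes. The numbers of occurrences of positions in the lists have bounded second moments, so only $o(N)$ tickets are affected on average. Thus $(l_j)$ is stable.

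Given $(\tau,\beta)$, the $f_j$ are independent. Their density with respect to the uniform law is
\begin{equation}\label{dens}
w(\tau_{\beta z^l})\Big/\frac1K\sum_{l'}w(\tau_{\beta z^{l'}}).
\end{equation}
By Lemma \ref{rows}, (\ref{w}) and the law of large numbers, the denominator is $\approx1$ in $L^1$. Assertion (b) now follows from Lemma \ref{rows}, (\ref{marg}), the bound $\lim\EE|w-w_0|(\tau_u)\le6\theta$, and the fact that $b/k\to\infty$.

\smallskip\noindent{\em Step 3: comparison of deficiencies.}
Add to $\omega$ a uniform index $J\in[b]$, and let $F=(J,O_*,e_{<J},f_{>J})$. This is an observation. Apply Lemma \ref{pin} to $\tau$ and $F$, obtaining $S$ and $\pi$. Telescoping $D(e_{\le j},f_{>j}\mid O_*,\tau_S)$ over $j$ gives
\begin{equation}\label{hyb}
D(f\mid O_*)-D(e\mid O_*)=b\,\big[D(f_J\mid F,\tau_S)-D(e_J\mid F,\tau_S)\big]+o(N).
\end{equation}
Extend $w$ bilinearly and put $v(x,y)=\log w(\pi_x,\pi_y)$. This function is bounded in terms of $\theta$ and $L$. By (\ref{dens}), Lemma \ref{pin}(2) and Lemma \ref{rows},
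$$D(f_J\mid F,\tau_S)\approx\EE\,w(\pi_{u'})v(u')\approx\EE\,w(\pi_u)v(u)\approx\EE\,w(\tau_u)v(u).$$

For the old edge, the variational formula for relative entropy and (\ref{w}) give
$$D(e_J\mid F,\tau_S)\ge\EE v(e_J)+1-\EE w(\pi_u)\approx\EE v(e_J).$$
The hypothesis on $e$ and the admissibility of $\tau$ imply
$$\sum_jI(e_j;e_{<j},\tau\mid O_1)\le\eta b+o(N).$$
The new edges depend only on $(\tau,\beta)$ and fresh tickets. So by Pinsker's inequality, the laws of $(F,\tau,e_J)$ and $(F,\tau,e^*)$ are within $\sqrt{2\eta}+o(1)$ of each other. Applying (\ref{test}) to the stable field $\pi$, we get
$$\EE v(e_J)\approx\EE v(e^*)\approx\EE\,w_0(\tau_u)v(u).$$

Finally, $\log\theta\le v\le\log(1/\theta)+\theta e^v$. Therefore
$$(w-w_0)v\le(c+w_0-w_1)\log(1/\theta)+\theta e^v .$$
The bracket in (\ref{hyb}) is thus at most $O(\theta\log(1/\theta))$ in the limit. This proves (a). \hfill$\Box$

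\subsection{}\label{iter}
{\bf Proof of Proposition \ref{iid}.}
Fix a small $\eps>0$, put $L=1/\eps$, take $\eta$ from Lemma \ref{batch}, and let $r=\lceil L/\eta\rceil$. At each stage the {\em state} consists of $\beta$, the remaining old edges, and the new edges made so far. It is an observation. Let $D_0$ be its deficiency and $D_1$ its deficiency given $\sigma$. Initially $D_0=0$ and $D_1\le N\log|A|$.

Suppose that $m\ge\eps N$ old edges of some sort remain. Shuffle them by an independent uniform permutation, which is added to $\omega$. This increases neither $D_0$ nor $D_1$. Let $a_j$ be the deficiency of the $j$-th of these edges given the previous ones, $\sigma$, and the rest of the state. By exchangeability, $a_j$ is nondecreasing. Put $j_t=m-\lceil\eps^tm\rceil$ for $1\le t\le r+1$. There are two cases.
\begin{itemize}
\item If $a_{j_{r+1}}>L$, discard the edges after $j_{r+1}$. Then $D_1$ drops by at least $L$ per discarded edge.
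\item Otherwise $a_{j_{t+1}}-a_{j_t}\le\eta$ for some $t\le r$. Discard the edges after $j_{t+1}$. Replace those with index in $(j_t,j_{t+1}]$ using Lemma \ref{batch}, where $O$ is what remains of the state. At most $2\eps$ edges are discarded per replaced edge.
\end{itemize}
The choice of case and of $t$ is deterministic. Each batch is therefore a uniform subset of the original edges of its sort, independent of $(G,\sigma)$, and has the required empirical law.

Each step removes at least $\eps^{r+2}N$ old edges, so the number of steps is bounded. At the end we discard the remaining $O(\eps N)$ old edges. The replacements add $O(\eps N)$ in total to $D_0$ and to $D_1$. Since $D_1\ge0$, the first case discards $O(N/L)$ edges. Thus all but $O(\eps N)$ old edges have been replaced, and finally $D_0=O(\eps N)$.

By Marton's inequality, changing $O(\sqrt\eps N)$ of the selected pairs on average makes them independent and uniform. Add independent short pairs in place of the discarded edges. Each row then carries a copy of $\GG_n$, up to $o(n)$ edges. Color it by $\sigma\circ\beta$. By Lemma \ref{rows} and Lemma \ref{batch}(b), the statistic of a uniform row is at expected distance $O(\sqrt\eps)$ from $\nu$. So $\lim\phi_n(\nu)=O(\sqrt\eps)$. Both $\eps$ and the ultrafilter were arbitrary. \hfill$\Box$

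\subsection{}
{\bf Proof of Proposition \ref{gluing}.}
The exponential bound follows from the convergence and Azuma's inequality for random permutations. To prove convergence we simulate $\gamma M_n$ inside $\GG_n$.

Call a set of vertices {\em definable} if it is obtained from $[n]$ by a fixed finite sequence of operations of two kinds. The first kind are Boolean operations. The second kind take $S$ to the set of heads of edges of a given sort with tail in $S$, or the same with heads and tails reversed. Membership in a definable set is a local property, so its density converges in probability.

Let $\zeta(G)$ be the coloring which records membership in all the sets of such a sequence. Suppose that $G,G'$ are large samples, and that a coloring $\zeta'$ of $G'$ has statistic within $o(1)$ of that of $\zeta(G)$. Then
\begin{equation}\label{rigid}
\zeta'=\zeta(G')\quad\mbox{outside a proportion $o(1)$ of the vertices.}
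\end{equation}
This follows by induction along the sequence. Boolean relations are read from the vertex statistic. For the other operations, the edge statistic and the uniform integrability of degrees show that the set claimed by $\zeta'$ almost contains the true one. The two sets have the same limiting density, so they almost coincide.

Fix $\delta>0$. We first use some sorts to assign types: the type of $x$ is determined by the first of these sorts, if any, for which $x$ is a head. Suitable densities $\alpha_i$ give the required proportions.

Next we treat the pairs of classes in turn, each in a bounded number of rounds. A round uses a fresh sort of small density $\alpha$. An edge $(x,y)$ of this sort is {\em accepted} if $x$ has an unused side of the first class and $y$ has an unused side of the second. At the end of the round these sides are marked as used. The sets of used sides are definable.

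If the unused sides of the two classes have densities $d$ and $d'$, a round accepts $(\alpha dd'+o(1))n$ edges. A proportion $O(\alpha)$ of them involve a repeated side. We stop when the limiting count is less than $\delta$ below the desired frequency. Until then $d,d'\ge\delta$, so the process ends. Take $\alpha<\delta$ and delete the edges which involve repeated sides.

The result is a partial gluing $M(G)$ with frequencies within $O(\delta)$ of the desired ones. Given the types, its law is invariant under class-preserving permutations. Partial gluings with the same edge counts form one orbit under these permutations. So, after renumbering the triangles, $M(G)$ can be coupled with $\gamma M_n$ to agree outside $O(\delta n)$ sides.

Now let $G,G'$ be independent samples of any two large sizes. Given a coloring of $M(G)$, label each vertex by $\zeta(G)$ and by its $r$-view. By Proposition \ref{iid}, with high probability every such labeling is matched, up to $o(1)$ in its statistic, by a labeling of $G'$.

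Whether an edge is accepted can be read from its sort and the values of $\zeta$ at its ends. So by (\ref{rigid}), all but a proportion $O(\delta)$ of the sides in $M(G')$ are glued along an edge whose two claimed views agree where they overlap. Color each triangle of $M(G')$ by the root color of its claimed view. The claimed views are then the true ones outside a proportion $O_r(\delta)$ of the triangles.

By symmetry, the two sets $\R_{q,r}$ are within $O_r(\delta)$ of each other with high probability. Since $\delta$ is arbitrary, the proposition follows. \hfill$\Box$

\section{Asymptotic behavior of the Delaunay triangulation}\label{As}

In this section $X\in\M_{g,1}$ is random and carries the horocycle of length
$$\rho=2\pi^2g.$$
Its Delaunay triangulation has $n=4g-2$ triangles. From an oriented edge one sees, in the universal cover, a trivalent tree of triangles with $\lambda$-lengths. Let $\mu_X$ be the law of this labeled tree when the edge is uniform.

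Let $\Pi$ be the Poisson process on $\mathcal H$ with intensity $du$. Three points of $\Pi$ span a triangle if they lie on an ellipse centered at $0$ with no point of $\Pi$ inside. These triangles are dual to the ideal Poisson-Voronoi tessellation, whose edges form a trivalent tree \cite[Theorem 1.3]{DCELU}. Their union is therefore convex. Its ideal vertices are dense, so the triangles tile $\HH$.

Let $\mu$ be the Palm law of this triangulation seen from an oriented edge. It is ergodic under change of the root, because $PSL_2(\mathbb R)$ acts ergodically on $\Pi$.

\begin{theo}\label{local}
As $g\to\infty$, $\mu_X\to\mu$ weakly in probability.
\end{theo}

\subsection{}
{\bf Attaching a triangle.}
A {\em polygon} $\cP$ in $X$ is built from an oriented simple arc, regarded as having two sides, by successively attaching to a side an ideal triangle embedded in the complement. We call $\cP$ {\em regular} if its complement $Y$ is connected and no two sides have become identified.

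In that case $Y$ is the union of a compact core $Y_0$ with geodesic boundary and a crown on each boundary component. The spikes of the crowns cut out horocyclic arcs, whose lengths $h_j$ we call {\em widths}. The {\em shape} of $\cP$ is the isometry type of the pair $(X-Y_0,\cP)$.

Give the pairs $(X,\cP)$ the Weil-Petersson measure times counting measure. By the integration formula, conditionally on the shape, $Y_0$ is a random surface with the given boundary lengths, and the crowns are attached with independent uniform twists.

A regular polygon is {\em $K$-wide} if it has at most $K$ triangles, its $\lambda$-lengths lie in $[1/K,K]$, and its widths are at least $\rho/K$. All estimates below are uniform over almost all $K$-wide shapes. Note that $\sum h_j=\rho-O(1)$.

Let $u_j$ be the consecutive vertices of a lifted crown, with signs chosen so that $\lambda_j=\det(u_j,u_{j+1})>0$. Then
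$$u_{j+1}/\lambda_j+u_{j-1}/\lambda_{j-1}=h_ju_j .$$
For a wide polygon, nonconsecutive vertices therefore have $\lambda$-length at least a constant times $g$.

In the {\em chart of $u_j$}, the horocycle $u_j$ is $\operatorname{Im}z=1$ and the adjacent sides are $\operatorname{Re}z=0$ and $\operatorname{Re}z=h_j$. By the recursion, the lifted boundary of $Y_0$ is a semicircle between these two lines, with endpoints within $O(1/g)$ of $0$ and $h_j$. In particular, a crown with $k$ spikes is bounded by a closed geodesic of length $2k\log g+O(1)$.

Fix a lift of $\cP$ and a side $e=v_1v_2$. With suitable signs, the horocycles {\em beyond} $e$ are the points $xv_1+yv_2$ with $x,y>0$. Call such a point $u$ a {\em candidate} if $v_1v_2u$ is a lift of a triangle embedded in $Y$. Let $\cP+u$ be the resulting polygon.

\begin{lemm}\label{step}
Let $\cP$ be $K$-wide, and let $R$ be a set of points beyond $e$ with $x,y\le K$. Conditionally on the shape:
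\begin{enumerate}
\item With probability $1-o(1)$, the polygon $\cP+u$ is regular for every candidate $u\in R$.
\item The candidates in $R$ with $\cP+u$ regular have intensity at most $(1+o(1))\,du$.
\item For each $\eps>0$ there is $K'$ such that the expected number of candidates in $R$ for which $\cP+u$ is $K'$-wide is at least $|R|-\eps-o(1)$.
\end{enumerate}
\end{lemm}
\noindent{\bf Proof.}
Let $B$ be the lifted boundary of $Y_0$ in the crown of $e$, and let $o$ be the point where $e$ meets the horocycle $v_1$. Seen from $o$, the endpoints of $B$ are within $O(1/g)$ of those of $e$.

A candidate $u\in R$ has bounded $\lambda$-lengths to $v_1$ and $v_2$. So it belongs to a different lifted crown, with boundary $B'$. The common perpendicular of $B$ and $B'$ projects to a simple orthogeodesic of $Y_0$. If this arc is nonseparating, then $\cP+u$ is regular, and conversely. In the chart of $u$, the point $o$ lies under $B'$ at a height bounded below. The length $d$ of the arc therefore satisfies
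$$d\le\log g+O(1).$$

We count simple orthogeodesics through the pairs of pants they span. Let $L$ be the length of the boundary geodesic covered by $B$. Below, $\ell_1$ and $\ell_2$ denote lengths of other boundary curves of the pants. All these lengths are $O(\log g)$, so (\ref{V3}) applies.

\smallskip\noindent{\em Separating arcs.}
Here $\ell_1+\ell_2\le L+2d$. If both curves are interior, (\ref{V1}) and (\ref{V2}) show that the volume ratios sum to $O(g^{-2})$ over all topological types. The expected number of such arcs is then at most $g^{-2+o(1)}e^{\max d}=o(1)$.

If the second curve is a boundary component of $Y_0$, then $\ell_2\ge2\log g-O(1)$. The expected number is then at most $g^{-1+o(1)}e^{\max d-\ell_2}=o(1)$. This proves (1).

\smallskip\noindent{\em Nonseparating arcs.}
By (\ref{V1}), removing the pants multiplies the volume at zero boundary lengths by $(1+o(1))/(8\pi^2g)$. For an arc to another boundary component, of length $L'$,
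$$\cosh\tfrac{\ell_1}2=\sinh\tfrac L2\sinh\tfrac{L'}2\cosh d-\cosh\tfrac L2\cosh\tfrac{L'}2 .$$
Up to a factor $1+o(1)$, the expected number of these arcs is
$$\frac1{8\pi^2g}\cdot\frac{LL'}{4\sinh\frac L2\sinh\frac{L'}2}\cdot2\sinh\tfrac{\ell_1}2\,d\ell_1=\frac{LL'}{8\pi^2g}\,d(\cosh d).$$

For an oriented arc which returns to the same component at distance $t$ along it,
$$\cosh\tfrac{\ell_1}2=\sinh\tfrac t2\sinh\tfrac d2,\qquad\cosh\tfrac{\ell_2}2=\sinh\tfrac{L-t}2\sinh\tfrac d2 .$$
The Jacobian of the right sides with respect to $(t,d)$ is $\frac18\sinh d\,\sinh\frac L2$. So the corresponding count is
$$\frac1{8\pi^2g}\cdot\frac{L}{2\sinh\frac L2}\cdot4\sinh\tfrac{\ell_1}2\sinh\tfrac{\ell_2}2\,d\ell_1d\ell_2=\frac{L}{8\pi^2g}\,dt\,d(\cosh d).$$

Let $s,s'$ be the positions of the two feet relative to the crowns. The twists are uniform. Hence in both cases the intensity of arcs is
\begin{equation}\label{int}
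\frac{1+o(1)}{8\pi^2g}\;ds\,ds'\,d(\cosh d)
\end{equation}
wherever the formulas give positive lengths $\ell_i$, and zero elsewhere.

The measure $ds\,d(\cosh d)$ is the invariant measure on geodesics disjoint from $B$. So $ds\,ds'\,d(\cosh d)$ is the Liouville measure of the position of the chart of $u$. By (\ref{liou}), the intensity (\ref{int}) equals
$$(1+o(1))\,\rho^{-1}\,du\,dx',$$
where $x'$ is the real part of $o$ in that chart. If $u$ is a lift of the $j$-th spike, then $0<x'<h_j$. Summing over $j$ gives (2).

\smallskip\noindent{\em The lower bound.}
Restrict $u$ to a compact subset of the open quadrant, and $x'$ to $[\delta h_j,(1-\delta)h_j]$. In the chart of $u$, the geodesic $B$ is then a semicircle of bounded size near $x'$. So it lies under $B'$, and $d=\log g+O(1)$. The first foot is within $O(1)$ of $o$, and the second is within $O(1)$ of the top of $B'$. If the feet lie on the same boundary component, they are at least $\log g-O(1)$ apart along it. Thus (\ref{int}) applies throughout this range.

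Extend the arc by the short perpendicular from its first foot to $e$, and by the vertical ray from its second foot to $u$. The nearest point projections of these extensions to $\partial Y_0$ stay within $O(1)$ of the respective feet. So they are embedded and disjoint. We obtain a simple path from $e$ to a spike. Sliding its initial point to the two ends of $e$ gives an embedded triangle, so $u$ is a candidate.

Up to bounded errors, the width $h_j$ splits into $x'$ and $h_j-x'$, and the other widths are unchanged. Hence $\cP+u$ is $K'$-wide for some $K'$. Taking $\delta$ small and the compact set large proves (3). \hfill$\Box$

\subsection{}
{\bf Empty regions.}
For a side $e$ and $-\infty\le t<1$, put
$$R(e,t)=\{u\mbox{ beyond }e\mid\kappa_e(u)<t\}=\{x,y>0,\ x^2+y^2-2txy<1\}.$$
A {\em region} for $\cP$ is a union $R=\bigcup_eR(e,t_e)$ over the sides. Extend the edges of $\cP$ to a triangulation as in \S\ref{Del}. Each side $e$ then has an outer apex. Say that $R$ is {\em empty} if it contains none of these apexes. Let $p(\cP,R)$ be the probability of this event given the shape.

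\begin{lemm}\label{void}
For every $K$, we have $p(\cP,R)=e^{-|R|}+o(1)$, uniformly over $K$-wide polygons and regions with $x,y\le K$.
\end{lemm}
\noindent{\bf Proof.}
Order the points of $R$ first by side and then by $\kappa_e$. Let $R_u$ be the set of points preceding $u$. If $u$ is beyond $e$, the part of $R_u$ beyond $e$ is $\{Q<1\}$, where $Q$ is the form of the new triangle. So, up to a null set, $R_u$ is a region for $\cP+u$. Its parts beyond the two new sides are empty exactly when these sides are Delaunay.

By the uniqueness in \S\ref{Del}, the point $u$ is the first apex of $\cP$ in $R$ if and only if $u$ is a candidate and $R_u$ is empty for $\cP+u$. The shape of $\cP+u$ determines that of $\cP$. So Lemma \ref{step}(1) gives
$$p(\cP,R)=1-\EE\sum_up(\cP+u,R_u)+o(1),$$
where the sum is over candidates in $R$ with $\cP+u$ regular. On the other hand,
$$e^{-|R|}=1-\int_Re^{-|R_u|}\,du .$$

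We claim that $|p(\cP,R)-e^{-|R|}|\le|R|^j/j!+o(1)$ for all $j$ and $K$. This is trivial for $j=0$. If it holds for $j$ and all $K$, then parts (2) and (3) of Lemma \ref{step} bound the difference by
$$\int_R\frac{|R_u|^j}{j!}\,du+O(\eps)+o(1)=\frac{|R|^{j+1}}{(j+1)!}+O(\eps)+o(1)$$
for every $\eps>0$. This proves the claim. Now let $j\to\infty$. \hfill$\Box$

\medskip\noindent{\bf Proof of Theorem \ref{local}.}
Consider an oriented nonseparating simple arc with $\lambda$-length $\lambda$ and widths $h_1$ and $h_2=\rho-h_1$. Its core has boundary lengths given by $2\cosh(L_i/2)=\lambda h_i$. In the wide range, the expected number of these arcs is
$$\frac{1+o(1)}{8\pi^2g}\,4\sinh\tfrac{L_1}2\sinh\tfrac{L_2}2\,dL_1dL_2=(1+o(1))\,\lambda\,d\lambda\,dh_1 .$$

Fix a finite connected pattern of $j\ge1$ triangles at the root edge, with successive apexes $u_1,\dots,u_j$. Restrict to configurations in which the $\lambda$-lengths of each triangle satisfy the strict triangle inequalities and the inner edges are Delaunay. Such a polygon belongs to the Delaunay triangulation exactly when the region $R$ with
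$$t_e=-\kappa_e(\mbox{inner apex of }e)$$
is empty. By Lemmas \ref{step} and \ref{void}, the expected counting measure of its occurrences, divided by $\rho$, is asymptotically at least
\begin{equation}\label{mecke}
e^{-|R|}\,\lambda\,d\lambda\,du_1\cdots du_j .
\end{equation}

By concavity across the inner edges, $R$ is the union of the ellipses of the $j$ triangles, up to a null set. The Mecke formula for $\Pi$ therefore shows that (\ref{mecke}) is a multiple of the corresponding marginal of $\mu$. The multiple does not depend on the pattern, so we compute it for one triangle.

In that case $\lambda\,d\lambda\,du=da\,db\,d\lambda$. Write $(a,b,\lambda)=D(\sin\alpha_1,\sin\alpha_2,\sin\alpha_3)$ with $\sum\alpha_i=\pi$. Then $|R|=\pi D/2$, and the total mass is
$$\int_0^\infty D^2e^{-\pi D/2}\,dD\int\sin\alpha_1\sin\alpha_2\sin\alpha_3\,d\alpha_1d\alpha_2=\frac{16}{\pi^3}\cdot\frac{3\pi}8=\frac6{\pi^2}.$$
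Now $6\rho/\pi^2=12g$, while $X$ has $12g-6$ oriented Delaunay edges. So the lower bound accounts for all the mass, and $\EE\mu_X\to\mu$.

Each $\mu_X$ is invariant under change of the root. Any limit in law of $\mu_X$ is thus a random invariant measure with mean $\mu$. By ergodicity it equals $\mu$. \hfill$\Box$

\subsection{}\label{reglue}
{\bf Regluing.}
Let $\Omega$ be the set of gluings of $n=4g-2$ numbered oriented triangles, connected or not, together with $\lambda$-lengths for which all edges are Delaunay. It carries the measure $\Leb=\prod d\log\lambda_e$. We define two subsets:
\begin{itemize}
\item $\Omega_1$, where there is one cusp, with horocycle length in $[\rho,(1+1/g)\rho]$;
\item $\widetilde\Omega$, where every horocycle has length in $[1/n,n^2]$.
\end{itemize}
By (\ref{penner}), normalized Lebesgue measure on $\Omega_1$ describes the random surface $X$, with its triangles and sides numbered at random. The slight change of horocycle does not affect Theorem \ref{local}.

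\begin{lemm}\label{poly}
$\Leb(\widetilde\Omega)\le n^{O(1)}\Leb(\Omega_1)$.
\end{lemm}
\noindent{\bf Proof.}
Let $m=n/2$, $\Lambda=3\log n$ and $Z=n!\,3^n\pi^{2m}m!$. By (\ref{penner}) and (\ref{V1}), we have $\Leb(\Omega_1)\ge n^{-O(1)}Z$.

A component with Euler characteristic $-l$ has $s\le l+2$ cusps. Summing over $s$ and integrating over the lengths of its unlabeled horocycles gives the factor
$$c_l=\sum_{s\le l+2}\frac{\Lambda^s}{s!}\le\min(n^3,e\Lambda^{l+2}).$$
If $\sum l_i=m$, then $\prod l_i!\le m!\prod el_i(l_i/m)^{l_i}$. At most one $l_i$ exceeds $m/2$. So (\ref{V2}) and the exponential formula give
$$\Leb(\widetilde\Omega)\le Z\Big(1+\sum_{l\le m}y_l\Big)\exp\Big(\sum_{l\le m/2}y_l\Big),\qquad y_l=Cl\,(l/m)^l\,c_l .$$
For $l\le\sqrt m$ we have $y_l=O(l\Lambda^2(\Lambda/\sqrt m)^l)$. For $\sqrt m<l\le m/2$ we have $y_l=O(n^42^{-l})$. So the exponent is bounded. Finally, $y_l=O(n^4)$ for all $l$. \hfill$\Box$

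\medskip
For $\eps=2^{-j}$, divide the line into {\em bins}: intervals of length $\eps$ covering $[-1/\eps,1/\eps]$, and two half-lines. The {\em $\eps$-type} of a triangle is the triple of bins containing its values of $\log\lambda$.

\begin{prop}\label{tri}
Fix $q$, $r$ and $\eps_0$. Let $M$ be the gluing of a random element of $\Omega_1$, with its $\eps_0$-types. Then $\R_{q,r}(M)$ converges in probability to a deterministic set.
\end{prop}
\noindent{\bf Proof.}
Fix $\delta>0$ and use the finer $\eps$-types, where $\eps\le\eps_0$. Call an edge {\em safe} if the bins of its two triangles are bounded and the Delaunay inequality holds for all values in these bins. This depends only on the classes of its two sides. Call an edge, and its two sides, {\em free} if all edges of both adjacent triangles are safe.

Under $\mu$, the Delaunay inequalities are strict and the $\lambda$-lengths have densities. We apply Theorem \ref{local}, together with the law of large numbers for the numbering of sides. If $\eps$ is small, there is a set $\Omega_2\subset\Omega_1$ of probability tending to one on which the frequencies converge uniformly and at most $\delta n$ sides are not free.

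Call two elements of $\Omega$ {\em equivalent} if one is obtained from the other by a class-preserving permutation of the free sides, followed by a change of the free $\lambda$-lengths within their bins. These operations preserve $\Omega$. Indeed, safe edges remain safe, and the two triangles at an unsafe edge have no free side. They also preserve the set of free sides. So this is an equivalence relation. Conditionally on an equivalence class, under $\Leb$, the gluing is $\gamma_0M$, where $\gamma_0$ is a uniform class-preserving permutation of the free sides.

We can realize $\gamma_0$ as the first return map of a uniform class-preserving permutation $\gamma$ of all the sides. The two differ in at most $2\delta n$ places. Apply Proposition \ref{gluing} and then coarsen the types. We get a deterministic set $\mathcal K_\delta$ with the following property. In each equivalence class meeting $\Omega_2$, the set $\R_{q,r}$ is within $C_r\delta$ of $\mathcal K_\delta$ outside a proportion $e^{-cn}$ of the class.

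These equivalence classes lie in $\widetilde\Omega$ for large $n$. The total horocycle length changes by a factor at most $e^{3\eps}$. Also, every cusp meets a free edge, since otherwise its cycle of corners would already be a cusp of the original gluing. That gluing has only one cusp, which does meet free edges. A corner at a free edge has horocyclic length bounded below in terms of $\eps$.

The exceptional elements of $\Omega_2$ therefore have measure at most $e^{-cn}\Leb(\widetilde\Omega)$. By Lemma \ref{poly} this is $o(\Leb(\Omega_1))$. Since $\delta$ is arbitrary and $C_r$ does not depend on it, the proposition follows. \hfill$\Box$

\section{Random closed surfaces of high genus}\label{Rs}

\subsection{}
{\bf From triangles to functions.}
\begin{prop}\label{cusped}
For a random $X\in\M_{g,1}$, the set $\Q_q(X)$ converges in probability to a deterministic set $\Q_q$.
\end{prop}
\noindent{\bf Proof.}
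By a diagonal argument, there are events of probability tending to one on which Theorem \ref{local} and every instance of Proposition \ref{tri} hold uniformly. Let $X_j$ and $X'_j$ be two sequences from these events, with genera tending to infinity. Let $f_j:X_j\to[0,1]^q$ have converging statistics. By compactness and symmetry, it suffices to find, along a subsequence, functions $f'_j$ on $X'_j$ with the same limiting statistic.

The numbering of sides identifies each triangle with a standard ideal triangle $\Delta$. A function on the surface is then the same as a marking of the triangles by points of the compact space $L^\infty(\Delta,[0,1]^q)$. Pass to a subsequence along which the marked tree with its $\lambda$-lengths, seen from a uniform triangle of $X_j$, converges in law.

Approximate the marks by finite nets and the $\lambda$-lengths by bins. Proposition \ref{tri} and a diagonal choice give markings of $X'_j$ with the same limit law. Let $f'_j$ be the corresponding functions.

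All ideal triangles have the same area. So $f_v$ is obtained by developing the marked tree into $\HH$, starting from an independent uniform vector in $T^1\Delta$. This operation is continuous at every tree whose triangles tile $\HH$. Indeed, a compact set is then covered by finitely many triangles, whose positions depend continuously on finitely many $\lambda$-lengths. By Theorem \ref{local}, the limiting tree tiles $\HH$ almost surely. The continuous mapping theorem now shows that $f_j$ and $f'_j$ have the same limiting statistic. \hfill$\Box$

\subsection{}
{\bf Filling in the cusp.}
For $X\in\M_{g,1}$, let $\bar X\in\M_g$ be the conformal compactification with its hyperbolic metric. By the Schwarz lemma, the area forms satisfy $dA_{\bar X}\le dA_X$.

\begin{lemm}\label{fill}
\begin{enumerate}
\item If $E\subset\M_g$ has probability $p$, then $\{X\mid\bar X\in E\}$ has probability at least $(\frac12-o(1))p$.
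\item The distance between $\Q_q(X)$ and $\Q_q(\bar X)$ tends to zero, uniformly on $\M_{g,1}$.
\end{enumerate}
\end{lemm}
\noindent{\bf Proof.}
(1) The Weil-Petersson cometric is a fixed multiple of $\int|\varphi|^2/dA$ on quadratic differentials. The codifferential of $X\mapsto\bar X$ is the inclusion of quadratic differentials, and it does not increase this norm. So the map is $1$-Lipschitz.

The Weil-Petersson class is $2\pi^2\kappa_1$, and $\kappa_1$ has degree $2g-2$ on a fiber \cite{AC}. A generic fiber therefore has area $4\pi^2(g-1)$. By the coarea formula, the preimage of $E$ has volume at least $4\pi^2(g-1)\,p\,V_{g,0}$. By (\ref{V1}), $V_{g,1}\sim8\pi^2gV_{g,0}$.

(2) The function $dA_{\bar X}/dA_X$ is at most $1$, and its mean on $X$ is $(2g-2)/(2g-1)$. So it tends to $1$ in probability, and the two normalized area measures are asymptotically equal in total variation.

Given a tangent direction, lift the inclusion $X\to\bar X$ to a holomorphic self-map $F$ of the disc with $F(0)=0$ and $F'(0)>0$. Then $F'(0)^2$ is the above ratio at the base point. As $F'(0)\to1$, the map $F$ tends to the identity locally uniformly, with its derivative. The two pullbacks of a function $f$ differ by composition with $F$. They are therefore close in $\mathcal B_q$, uniformly in $f$. \hfill$\Box$

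\medskip\noindent{\bf Proof of Theorem \ref{main}.}
By Proposition \ref{cusped} and Lemma \ref{fill}(2), $\Q_q(\bar X)\to\Q_q$ in probability on $\M_{g,1}$. Apply Lemma \ref{fill}(1) to the set of closed surfaces for which the distance to $\Q_q$ exceeds a given $\delta>0$. \hfill$\Box$

\subsection{}
{\bf The isoperimetric profile.}
By \cite{BaP}, the function $I_X(t)^2-t^2$ is concave on a closed hyperbolic surface. So $\chi(t)=I_X(t)^2+t(1-t)$ is concave, nonnegative, and symmetric about $1/2$.

For large $g$ we have $h(X)<1$ by \cite{BCP}. Then $\chi(t_0)\le t_0$ for some $t_0\le1/2$, and concavity gives $\chi\le\chi(1/2)\le1/2$. The profiles $I_X$ are thus bounded, and equicontinuous on compact subsets of $(0,1)$.

\begin{lemm}\label{profile}
Let $X_j$ and $X'_j$ be closed surfaces for which $\Q_1(X_j)$ and $\Q_1(X'_j)$ have the same limit. If their profiles converge locally uniformly to $I$ and $I'$, then $I=I'$.
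\end{lemm}
\noindent{\bf Proof.}
Let $P_s$ be the heat semigroup, with $0<s<1/16$, and let $\langle\cdot\rangle$ denote the mean over a surface. Take nearly optimal domains $A_j\subset X_j$ of relative area $t$, and put $u=P_s1_{A_j}$. In curvature $-1$ one has \cite{Le}
$$|\nabla P_sf|\le e^sP_s|\nabla f|,\qquad\|P_s1_A-1_A\|_1\le C\sqrt s\,\ell(\partial A).$$
Hence
\begin{equation}\label{heat}
\langle u\rangle=t+o(1),\qquad\langle u(1-u)\rangle\le C\sqrt s+o(1),\qquad\langle|\nabla u|\rangle\le e^sI(t)+o(1).
\end{equation}
The heat kernel of $\HH$ and its gradient are integrable. So these three means are continuous functions of the statistic of $1_{A_j}$. There are therefore functions $f'_j:X'_j\to[0,1]$ for which $u'=P_sf'_j$ also satisfies (\ref{heat}).

Put $\theta=s^{1/4}$. By the coarea formula there is a regular value $c\in[\theta,1-\theta]$ such that $A'=\{u'>c\}$ satisfies
$$\frac{\ell(\partial A')}{\Area(X'_j)}\le\frac{e^sI(t)+o(1)}{1-2\theta}.$$
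Since $|1_{A'}-u'|\le u'(1-u')/\theta$, the relative area of $A'$ is $t+O(\theta)+o(1)$. Letting $j\to\infty$ and then $s\to0$ gives $I'(t)\le I(t)$. The reverse inequality follows by symmetry. \hfill$\Box$

\subsection{}
{\bf The Cheeger constant.}
It remains to exclude small domains. The following count is a variant of the one in \cite{M2}.

\begin{lemm}\label{small}
There is $\delta>0$ such that the following holds for a random $X\in\M_g$, with probability tending to one. If $A$ and $X-A$ are connected and $\Area(A)\le\delta\Area(X)$, then $\ell(\partial A)\ge\frac34\Area(A)$.
\end{lemm}
\noindent{\bf Proof.}
Use Fermi coordinates $(r,t)$ on the annular cover of a closed geodesic. The form $\sinh r\,dt$ is a primitive of the area form. It has norm less than $1$ and vanishes on the geodesic. If $A$ or its complement is an annulus, this gives $\ell(\partial A)\ge\Area(A)$. If one of them is a disc, the isoperimetric inequality in $\HH$ gives the same.

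Otherwise the boundary curves are essential and pairwise nonisotopic. So $A$ is isotopic to a subsurface $A_0$ with geodesic boundary, of Euler characteristic $-m$, say. Stokes' theorem applied to the above forms gives
$$|\Area(A)-2\pi m|\le\ell(\partial A).$$
If $\ell(\partial A)<\frac34\Area(A)$, it follows that $m\le4\delta g$ and $\ell(\partial A_0)\le L:=6\pi m$.

By the integration formula and (\ref{V1})--(\ref{V3}), the expected number of such $A_0$ with a given $m$ is at most
$$C\binom{2g-2}{m}^{-1}e^L\sum_{b\ge1}\frac{L^{2b}}{(2b)!}\le C\Big(\frac{e^{12\pi}m}{2g-2}\Big)^m .$$
Here $b$ is the number of boundary curves. For small $\delta$, the sum over $1\le m\le4\delta g$ tends to zero. \hfill$\Box$

\medskip\noindent{\bf Proof of Theorem \ref{cheeger}.}
By Theorem \ref{main}, there are events of probability tending to one on which $\Q_1(X)\to\Q_1$ uniformly. By equicontinuity and Lemma \ref{profile}, on these events $I_X$ converges locally uniformly to a single continuous function $I$.

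By an observation of Yau \cite{Y}, the infimum defining $h(X)$ may be restricted to domains which are connected and have connected complement. By \cite{BCP}, $h(X)\le2/\pi+o(1)<3/4$. So Lemma \ref{small} shows that, with probability tending to one,
$$h(X)=\min_{\delta\le t\le1/2}\frac{I_X(t)}t .$$
This converges to $h_*=\min_{\delta\le t\le1/2}I(t)/t$. Since $h(X)\le I_X(t)/t$ for every $t\le1/2$, the number $h_*$ is also the minimum over $(0,1/2]$. Finally $h_*>0$ by \cite{M2}, so $I$ is positive. \hfill$\Box$

\end{document}
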